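\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Fitt}{Fitt}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}\newcommand{\OO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cM}{\mathcal{M}}
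\newcommand{\cN}{\mathcal{N}}\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}\newcommand{\bS}{\mathbf{S}}
\newcommand{\bx}{\mathbf{x}}\newcommand{\bg}{\mathbf{g}}
\newcommand{\fr}{\mathfrak{r}}\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fw}{\mathfrak{w}}\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fk}{\mathfrak{k}}\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}\newcommand{\fu}{\mathfrak{u}}
\newcommand{\rb}{\overline{\rho}}\newcommand{\cc}{\mathsf{c}}
\newcommand{\old}{\mathrm{old}}\newcommand{\new}{\mathrm{new}}
\newcommand{\alg}{\mathrm{alg}}\newcommand{\Nm}{\mathrm{N}}
\newcommand{\tTheta}{{}^{t}\Theta}

\begin{document}

\title[Saito-Kurokawa lifts to $U(4)$]{Saito-Kurokawa Lifts to $U(4)$ and the
Bloch-Kato Conjecture for Hilbert Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F33, 11F67; Secondary 11F27, 11F41, 11F80}

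\begin{abstract}
Let $f$ be a Hilbert newform of level $1$ and parallel weight $2k-2$, with
$k>3$, over any totally real field $F$. Let $p>2k-2$ be unramified in $F$, and
assume that the residual image of $f$ contains $\SL_2(\F_p)$. We prove that the
length of $H^1_f(F,W_f(1-k))$ equals the valuation of $L_{\alg}(k,f)$. The prime
$p$ need not be ordinary, and nothing is assumed about auxiliary $L$-values. One
divisibility comes from congruences for Saito-Kurokawa lifts to a definite
unitary group. We turn it into an equality by computing the leading term of a
Selmer determinant over a patched deformation ring.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real field and let $f$ be a Hilbert newform over $F$ of
level $1$, trivial character and parallel weight $2k-2$, where $k>3$. The first
critical value of $L(s,f)$ to the right of the centre is at $s=k$, and Bloch and
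Kato \cite{BK} predict that it gives the size of a Selmer group. We prove the
$p$-part of this prediction,
\[
\len_{\OO}H^1_f(F,W_f(1-k))=\ord_\varpi L_{\alg}(k,f),
\]
for every prime $p>2k-2$ that is unramified in $F$ and at which the residual
image of $f$ contains $\SL_2(\F_p)$. Here $L_{\alg}$ is normalized by the
canonical period. The precise statement is Theorem \ref{thm:main}.

For $F=\Q$, Brown \cite{Br} adapted the method of Ribet \cite{Ri} and Wiles
\cite{Wi} to the Saito-Kurokawa lift of $f$. He showed that the Selmer group is
non-zero when $\varpi\mid L_{\alg}(k,f)$, provided that a certain Hecke operator
exists (as it does for ordinary $f$) and that a product of four auxiliary
$L$-values has smaller valuation. See \cite{AB} for square-free level. Over $\Q$
an upper bound comes from Kato's Euler system \cite{Ka}, and equalities have been
sought through the cyclotomic main conjecture. At ordinary primes this is work of
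Skinner and Urban \cite{SU}, whose ramification hypothesis was removed by Xu
\cite{Xu}. At non-ordinary primes Castella, Liu and Wan \cite{CLW} treat the
branch through the central point, and in weight greater than $2$ they need a
prime exactly dividing the level. For $F\neq\Q$, Wan \cite{Wan} proved one
divisibility at ordinary primes. No analogue of Kato's Euler system is available
for general $F$, and we know of no published exact formula at $s=k$ in this
setting.

We replace Brown's Siegel modular form by the theta lift of $f$ to a definite
group $U(4)$ attached to a CM extension $K/F$. By the Rallis formula its norm
involves $L(k,f)L(k,f\otimes\epsilon_{K})$. The use of that formula to produce
congruences follows \cite{HLS,BDS,Zh}. What has to be shown is that the lift does
not vanish modulo $p$. We do this by writing modular forms as sums of products of
two CM forms, and then writing each factor as a quaternary theta series. Both
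steps use the equidistribution theorem of Cornut and Vatsal \cite{CV} in the
manner of \cite{Va}. The lattice constructions of Bella\"iche and Chenevier
\cite{BC} then show that an $L$-element divides the determinant of a Selmer
complex over $K$, up to controlled errors (Theorem \ref{thm:congruence}).

It remains to remove the errors, to separate $f$ from its quadratic twist, and to
obtain the opposite inequality. For this we choose Taylor-Wiles primes so that,
over the patched ring, the Selmer complexes are given to first order by generic
matrices. Their determinants are then coprime, which separates the twists. After
one prime of the kind used by Kolyvagin (see \cite{MR}) is added, the determinant
has too few factors for the divisibility to be strict. Modular symbols and zeta
elements have been patched before, by Dimitrov \cite{Dim} and Fouquet \cite{Fo}.

Our image hypothesis is stronger than the irreducibility assumed in \cite{Br}.
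For $F=\Q$ the two agree once $p>8k-11$ (see Section \ref{sec:example}). We do
not treat small residual image, higher level, or the other critical values.

\section{Notation and definitions}\label{sec:notation}

Let $d=[F:\Q]$, and let $\mathfrak d$ and $\A$ be the different and the adeles of
$F$. For a group $\mathcal G$ over $F$ put
$[\mathcal G]=\mathcal G(F)\backslash\mathcal G(\A)$. At a finite place $v$ we
have the ring of integers $\OO_v$, a uniformizer $\varpi_v$, the norm $q_v$, an
arithmetic Frobenius $\Fr_v$ and a generator $\iota_v$ of tame inertia. We write
$\Delta_v$ for the maximal $p$-quotient of $(\OO_v/\varpi_v)^\times$. Congruences
between integers are modulo $p$. The cyclotomic character $\varepsilon$ has
Hodge-Tate weight $1$ and reduction $\omega$.

Fix $\mathbb C\cong\mathbb C_p$. Let $E$ be a finite extension of the completed
maximal unramified extension of $\Q_p$ containing the eigenvalues of $f$. Let
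$\OO$, $\varpi$ and $\F$ be its ring of integers, uniformizer and residue field.
The theorem, and all the inclusions and divisibilities proved on the way, can be
checked after extending $E$, and we do so without comment. We write $a\sim b$ if
$a$ and $b$ differ by a unit.

Let $\rho_f:G_F\to\GL_2(\OO)$ be the representation attached to $f$, with
determinant $\varepsilon^{2k-3}$. Put $W_f=\rho_f\otimes E/\OO$ and let
$H^1_f$ denote the Selmer group of \cite{BK}. Let $\rb$ be the reduction of
$\rho_f(2-k)$, so that $\det\rb=\omega$. \emph{Throughout, $k>3$, the prime
$p>2k-2$ is unramified in $F$, and the image of $\rb$ contains $\SL_2(\F_p)$.}
In particular $p\ge7$, and none of the arithmetic groups below has $p$-torsion.
By Dickson's theorem the image of $\rb$ contains $\SL_2(\F')$, and the square of
each element $\gamma$ lies in $\det(\gamma)\SL_2(\F')$, for some finite field
$\F'$. Hence the image contains $\F_p^\times\SL_2(\F_p)$, even after restriction
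to a multiquadratic extension of $F$.

Hilbert modular forms are functions on $[\PGL_2]$, of level prime to $p$. We
shift level subgroups by $\mathfrak d$, so that the Fourier coefficients of a
form of level $1$ are indexed by integral ideles. A form is \emph{integral} if
its Fourier coefficients lie in $\OO$. By the $q$-expansion principle this is
preserved by $\GL_2(\A_f^p)$.

An eigenform $g$ of weight $2k-2$ gives the differential form
$g(z)\prod_j(z_jX_j+Y_j)^{2k-4}dz_j$. Let $\omega_g^\pm$ be the components of its
class on which all $d$ complex conjugations act by $\pm1$. The canonical period
$\Omega_f^\pm$ is defined by the condition that $\omega_f^\pm/\Omega_f^\pm$ is a
primitive class in the cohomology with coefficients in
$\bigotimes_j\mathrm{Sym}^{2k-4}\OO^2$. Let $\eta$ be a character of $G_F$ with
$\eta^2=1$, unramified at $p$ and totally even or totally odd. We put
\[
L_{\alg}(k,f,\eta)=\frac{L(k,f\otimes\eta)}{(2\pi i)^{dk}\,\Omega_f^\pm},
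\qquad L_{\alg}(k,f)=L_{\alg}(k,f,1),
\]
with the sign dictated by the parities of $k$ and $\eta$. These values are
non-zero because they lie in the region of absolute convergence.

Call a CM quadratic extension $K/F$ \emph{admissible} if all places dividing
$2p\mathfrak d$ split in $K$, exactly one finite place $\fr$ ramifies,
$q_\fr^2\not\equiv1$, and $\rb(\Fr_\fr)$ has no eigenvalue $\pm q_\fr$ or
$\pm q_\fr^2$. We write $\epsilon$ for the quadratic character of $K/F$.

\begin{lemma}\label{lem:fields}
There are infinitely many admissible fields in which finitely many given places,
prime to $2p\mathfrak d$, are split or inert as prescribed.
\end{lemma}

\begin{proof}
Take $K=F(\sqrt{-a})$, where $a\gg0$ generates a prime $\fr$ and $-a$ lies in the
required local square classes. We may give $q_\fr$ any value in
$(-1)^d\F_p^{\times2}$, and this set contains an element other than $\pm1$. These
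conditions fix $\Fr_\fr$ in an abelian extension. Since $\SL_2(\F_p)$ is perfect,
$\tr\rb(\Fr_\fr)$ can still take at least $p$ values, of which at most four are
forbidden.
\end{proof}

By quadratic reciprocity, we can make the ramified prime of the new field split
in a given admissible field, by prescribing the behaviour of the ramified prime
of the latter.

\section{Periods and Hecke algebras}\label{sec:periods}

In this section we interpolate the values $L(k,g\otimes\eta)$ over a Hecke
algebra. All auxiliary places are taken prime to $2p\mathfrak d$.

Let $Q$ be a finite set of \emph{Taylor-Wiles primes}: $q_v\equiv1$, and
$\rb(\Fr_v)$ has distinct eigenvalues, one of which is fixed. Note that neither
eigenvalue is $\pm1$. If $d$ is odd, fix also a prime $\fs$ such that
$q_\fs^4\not\equiv1$ and $\rb(\Fr_\fs)$ has eigenvalues $-1,-q_\fs$. \emph{If $d$
is even, the prime $\fs$, the prime $\fw$ of Section \ref{sec:theta} and the
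elements $x,y$ below are not needed, and every mention of them is to be deleted.}

Let $U\subset\PGL_2(\A_f)$ be maximal outside $Q\cup\{\fs\}$ and Iwahori at
$\fs$. At $v\in Q$ let it be the subgroup of the Iwahori group on which the ratio
of the diagonal entries is trivial in $\Delta_v$. Localize the integral cusp
forms of weight $2k-2$ and level $U$ at $\rb$ and at the chosen eigenvalues of
the operators $\mathbf U_v$ (the eigenvalue $-1$ at $\fs$). Call the result $S$
and its Hecke algebra $\T$. Let $\T^\old$ and $\T^\new$ be the quotients acting
on the $\fs$-old and $\fs$-new forms.

Let $R$ classify deformations $\rho$ of $\rb$ with determinant $\varepsilon$ that
are Fontaine-Laffaille at $p$ with weights $2-k,k-1$ and unramified outside $p$,
$Q$ and $\fs$. In a suitable basis
\[
\rho(\Fr_\fs)=\diag(q_\fs/\alpha,\alpha),\qquad
\rho(\iota_\fs)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad y=\alpha+1,\qquad xy=0,
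\]
with $x,y$ in the maximal ideal. At $v\in Q$ the eigenvalues of $\rho(\iota_v)$
are $(1+t_v)^{\pm1}$, where $1+t_v$ is a diamond operator generating $\Delta_v$.

Let $\mathrm H^\pm$ be the corresponding localizations of the degree $d$
cohomology at the prime-to-$\fs$ part of $U$. Let $B$ be the totally definite
quaternion algebra ramified at no finite place other than $\fs$, and let
$\mathcal B$ be the corresponding localized module of forms on $B^\times/F^\times$.

\begin{proposition}\label{prop:RT}
We have $R=\T$, $R/(x)=\T^\old$ and $R/(y)=\T^\new$. These rings are reduced
complete intersections, and the last two are free over
$\OO[\prod_{v\in Q}\Delta_v]$ of rank independent of $Q$. The modules $S$,
$\mathrm H^\pm$ and $\mathcal B$ are free of rank one over $\T$, $\T^\old$ and
$\T^\new$ respectively. The new and old forms in $S$ are $xS$ and $yS$.
\end{proposition}

\begin{proof}
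The operators at $p$ lie in the image of $R$, being traces of Frobenius on
Fontaine-Laffaille modules. Suppose first that $Q$ is empty. The local conditions
defining $R/(x)$ and $R/(y)$ are formally smooth of the expected dimension (see
\cite[\S2.4.1]{CHT} at $p$). As $\rb$ has non-solvable image, the localized
cohomology of Hilbert modular varieties with torsion coefficients is concentrated
in degree $d$ \cite{CT}. Also $\mathcal B\neq0$, by level raising \cite{Ra}.
Diamond's patching argument \cite{Dia} (compare \cite{Dim}) therefore shows that
$\mathrm H^\pm$ and $\mathcal B$ are free over $R/(x)$ and $R/(y)$, and the rank
is one by multiplicity one. For general $Q$ these modules are free over
$\OO[\prod\Delta_v]$ with the previous ones as coinvariants, so Nakayama's lemma
gives the same conclusion.

Each of the three deformation rings has a presentation over $\OO$ with no more
relations than generators. They are finite over $\OO$, since $xy=0$, and so are
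flat complete intersections. No form is both old and new, so
$R[1/p]=\T^\old[1/p]\times\T^\new[1/p]$ and $R=\T$. Finally
$S=\Hom(\T,\OO)\cong\T$ by Fourier expansions, and $(x)$ and $(y)$ are each
other's annihilators.
\end{proof}

Let $w$ be the Atkin-Lehner involution at the primes dividing the level. The
Hecke algebra is self-adjoint for the pairing $(a,b)=a\cup wb$. For an eigenform
$g$ with first coefficient $1$ we put $(g,g)=(\omega_g^+,\omega_g^-)$.

Now fix an admissible field $K$ and a finite set $P$ of places disjoint from
$Q\cup\{\fs\}$. Suppose that every place of $\Sigma=P\cup Q\cup\{\fs\}$ splits in
$K$. Fix $\eta$ as in Section \ref{sec:notation}, ramified only in $P$ and
trivial on $\Fr_\fs$, and put $\psi_0=\eta|_{G_K}$. Fix a generator $s_0$ of $S$.
For an anticyclotomic character $\psi$ of finite order define
$\cL_K(\psi)\in\T\otimes E$ by
\begin{equation}\label{eq:defL}
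\cL_K(\psi)s_0=\sum_g\frac{L^\Sigma(k,g_K\otimes\psi)}{(2\pi i)^{2dk}(g,g)}\,g,
\end{equation}
where $g$ runs over the normalized eigenforms in $S$. For $v\in P$ let
$\cE_v=\det(1-q_v^{-2}\eta\rho(\Fr_v))$ if $\eta$ is unramified at $v$, and
$\cE_v=1$ otherwise.

\begin{lemma}\label{lem:factor}
There are elements $\cL_\eta\in\T^\old$, not depending on $K$, such that
$\cL_\eta(f)\sim L_{\alg}(k,f,\eta)$, and similarly for $\eta\epsilon$. The image
of $\cL_K(\psi_0)$ in $\T^\old\otimes E$ is
$\cL_\eta\cL_{\eta\epsilon}\prod_{v\in P}\cE_v^2$, up to a unit of $\T^\old$.
\end{lemma}

\begin{proof}
Work first at level prime to $\fs$. Write generators of $\mathrm H^\pm$ as
$b^\pm=\sum_g\omega_g^\pm/\Omega^\pm(g)$. The pairing between $\mathrm H^+$ and
$\mathrm H^-$ is perfect, so
$s^\old=\sum_g(g,g)g/\Omega^+(g)\Omega^-(g)$ generates $\Hom(\T^\old,\OO)$.

At $Q$ and at the conductor of $\eta$, an integral combination of translations,
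independent of $g$, turns the Kirillov function of $g$ into $\eta$ times the
characteristic function of the units. Integrating the result over the split torus
gives an $\OO$-valued form on $\mathrm H^\pm$ whose value on $\omega_g^\pm$ is
$(2\pi i)^{-dk}L^Q(k,g\otimes\eta)$, up to a unit independent of $g$. Write this
form as pairing with $\cL_\eta b^\mp$. The $Q$-stabilization of
$\omega_f^\pm/\Omega_f^\pm$ is primitive, so it pairs to a unit with $b^\mp$. The
Euler factors at $Q$ are units, and the first assertion follows. Since $\eta$ and
$\eta\epsilon$ have opposite signs,
\[
\sum_g\frac{L^Q(k,g\otimes\eta)L^Q(k,g\otimes\eta\epsilon)}{(2\pi i)^{2dk}(g,g)}\,g
\sim\cL_\eta\cL_{\eta\epsilon}s^\old .
\]

The $\fs$-stabilization of $g$ is $g_\alpha=g-\alpha^{-1}w_\fs g$. Expanding the
pairing gives
$(g_\alpha,g_\alpha)=(\alpha-q_\fs/\alpha)(1-\alpha^{-2})(g,g)$, and the factor
here is $y$ times a unit of $\T^\old$. Moreover $ys_0$ generates the old forms,
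and the Euler factor at $\fs$ is a unit. Multiplying \eqref{eq:defL} by $y$ gives
the second assertion.
\end{proof}

\section{The Saito-Kurokawa correspondence for $U(4)$}\label{sec:sk}

In this section we define the lift, compute its norm and describe its image. We
keep $K$, $\Sigma$ and $\psi_0$ as above.

\subsection{The correspondence}
Let $H=U(1,1)$, let $V=K^4$ with the standard positive definite Hermitian form,
and let $G=U(V)$. The space $V$ is split at every finite place, so it contains an
$\OO_K$-lattice $\Lambda$ that is even and unimodular as a quadratic lattice over
$\OO_F$. We use the Weil representation of $H\times G$ with trivial splitting
characters. At a split place $H_v=\GL_2(F_v)$ and $G_v=\GL_4(F_v)$, and we use
the linear model on functions of $\bx\in M_{2\times4}(F_v)$, with rows
$\bx_1,\bx_2$.

Outside $\Sigma$ let $U_{H,v}$ be the standard maximal compact subgroup, let
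$U_{G,v}$ be the stabilizer of $\Lambda_v$, and let $\phi_v=1_{\Lambda_v}$. At
$v\in\Sigma$ let $U_{H,v}$ be as follows:
\begin{itemize}
\item for $v\in Q$, the Iwahori matrices with both diagonal entries trivial in
$\Delta_v$;
\item for $v\in P$, the elements of $\GL_2(\OO_v)$ whose determinant is trivial
in $\Delta_v$ and killed by $\eta$;
\item for $v=\fs$, the Iwahori subgroup.
\end{itemize}
For $v\in P\cup Q$ let $U_{G,v}\subset\GL_4(\OO_v)$ consist of the matrices whose
last two rows are $(X\,|\,u)$ with $X\equiv0\bmod\varpi_v$ and $u\in U_{H,v}$. At
$\fs$ we require only that the last row reduce to $(0,0,0,*)$. For $v\in\Sigma$
let $\phi_v$ be the characteristic function of $(0\,|\,1_2)U_{G,v}$.

Put $m=k-3$. At each infinite place take the Gaussian times the harmonic
projection of $\bx^m\otimes\overline\bx^m$. The denominators of this projection
have prime factors at most $2m+2<p$. We obtain a kernel $\theta_\phi(h,\gamma)$
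with values in the self-dual $\OO$-lattice of harmonic polynomials of bidegree
$(m,m)$. For $\gamma\in G(\A_f^p)$ its coordinates are integral cusp forms of
weight $2k-2$ in $h$, which we call \emph{theta series}.

Let $\cM$ be the self-dual module of integral forms on $G$ of this weight and
level $U_G$. Let $\cN$ be the module of integral cusp forms on $H$ of weight
$2k-2$ and level $U_H$. Summing against $\theta_\phi$ defines
\[
\Theta:\cM\to\cN,\qquad \tTheta:\Hom(\cN,\OO)\to\cM .
\]

The quotient of $H(\A)$ by its centre consists of the elements of $\PGL_2(\A)$
whose determinant is an idelic norm. Exactly one finite place ramifies in $K$, so
restriction identifies forms of level $U$ on $\PGL_2$ with forms of the
corresponding level on this quotient. Let $C$ be the maximal $p$-quotient of
$[U(1)]/\det U_H$. Let $\Psi$ be $\psi_0$ times the tautological character with
values in $\OO[C]$, viewed on $G_K$ through $z\mapsto z/\overline z$. The forms
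$g\cdot(\psi_0\xi)\circ\det$, with $g\in S$ and $\xi:C\to\OO$ any function, span
a localization $\bS=e\cN$ of $\cN$. It is free of rank one over
\[
A=\T[C],
\]
with generator $\mathbf s_0$ given by $g=s_0$ and $\xi=1_{\{1\}}$. We write
$w\bS$ for the module obtained by applying $w$ to $g$. The ring $A$ is generated
by the traces of $\rho\Psi$ on $G_K$, hence by spherical operators at split
places. The elements $\cL_K(\psi)$, as $\psi$ runs over the specializations of
$\Psi$, define $\cL_K\in A\otimes E$.

For $v\in P\cup Q$ let $\delta_1,\delta_2$ be the diamond operators given by a
generator of $(\OO_v/\varpi_v)^\times$ in the first or second diagonal entry.
They also act on $\cM$, through the lower right block. Put
\[
\tau=\prod_{v\in P\cup Q}\tau_v,\qquad
\tau_v=(1-\delta_1)(1-\delta_2),
\]
so that $\tau_v\sim\det(1-\rho\Psi(\iota_v))$ in $A$. Choose $\gamma_0\in G_K$
such that $\rb(\gamma_0)$ has non-zero lower left entry. The trace of
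$\gamma_0(\iota_\fs-1)$ on the Galois representation of an eigenform defines a
spherical Hecke operator on $\cN$. We call it the \emph{monodromy operator}. It
kills the $\fs$-old forms and acts on $\bS$ and $w\bS$ as $x$ times a unit.

\subsection{An inner product relation}
Let $h_K$ be the order of the minus part of the $p$-class group of $K$, and put
$\zeta=\zeta_F(-1)\in\Z_p$ and $c_K=h_K\zeta$.

\begin{proposition}\label{prop:rallis}
The form $e\Theta\tTheta\lambda$ depends only on the restriction of $\lambda$ to
$w\bS$. As this restriction runs over $\Hom(w\bS,\OO)$, the forms obtained make
up $c_K\cL_K\bS$. In particular $c_K\cL_K\in A$.
\end{proposition}

\begin{proof}
Put $[\bg,\bg']=\int_{[H]}\bg(h)\bg'(h^*)\,dh$, where $h^*$ is the conjugate of
$h$ by $\diag(-1,1)$ and $\vol(U_H)=1$. The substitution $h\mapsto h^*$ takes
$\theta_\phi$ to its complex conjugate, up to a diamond operator at $P$ that is a
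sign on $\bS$. We may therefore compute $\Theta\tTheta[\,\cdot\,,\bg]$, for $\bg$
in a cuspidal representation $\sigma$, by the Rallis inner product formula
\cite{Ich,GQT}. For Tamagawa measures this expresses the inner product of two
lifts as the product of the local integrals
\[
\int_{H_v}\langle h\phi_v,\phi_v\rangle\,
\overline{\langle\sigma_v(h)\bg_v,\bg_v'\rangle}\,dh.
\]
We normalize these by the inner product of $\bg_v$ and $\bg'_v$ and ignore powers
of $q_v$ at the finitely many ramified places.

At an unramified $v\notin\Sigma$ the integral is
$L_v(3/2,\sigma)/L_v(3,\epsilon)\zeta_v(4)$. The same holds at $\fr$. Indeed,
$\langle h\phi_\fr,\phi_\fr\rangle=q_\fr^{-2n}$ when $h$ moves the base vertex of
the tree by a distance $n$, and the distance operators satisfy
$\sum T_nX^n=(1-X^2)/(1-T_1X+q_\fr X^2)$. Passing from the Tamagawa measure on
$G$ to the one with $\vol(U_G)=1$ contributes
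$L_v(1,\epsilon)\zeta_v(2)L_v(3,\epsilon)\zeta_v(4)$ at each $v\notin\Sigma$. (At
$\fr$ the reductive quotient of $U_{G,\fr}$ is $\mathrm{Sp}_4$.)

At $v\in\Sigma$ the function $\langle h\phi_v,\phi_v\rangle$ is supported on
$U_{H,v}$. The integral and the change of measure together give the inverse
volume of the stabilizer of $(0\,|\,1_2)$ in $U_{G,v}$, which is
$\zeta_v(1)\zeta_v(2)$.

At infinity $\phi_v$ is a lowest weight vector for $H_v$. The integral is
therefore $\|\phi_v\|^2$ divided by the formal degree $(2k-3)/4\pi$. Up to powers
of $2$, $3$ and $\pi$, the norm $\|\phi_v\|^2$ is $m!^2$ times the dimension
$(2m+3)\binom{m+2}{2}^2/3$ of the space of harmonic polynomials. These numbers,
and the volume of $U(4)$, are units times powers of $\pi$.

Since $L(1,\epsilon)\zeta_F(2)$ is $c_K$ times a unit and a power of $\pi$, we
obtain
\begin{equation}\label{eq:rallis}
\Theta\tTheta[\,\cdot\,,\bg]=c\,L^\Sigma(3/2,\sigma)\,\bg,\qquad
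c\in c_K\OO^\times\pi^{\Z},
\end{equation}
with $c$ independent of $\bg\in\bS$. The pairing puts $\bS$ in duality with
$w\bS$ after inverting $p$, which gives the first assertion. A generator of
$\Hom(w\bS,\OO)$ is the first Fourier coefficient on the fibre over $1\in C$,
taken after applying $w$. Up to a unit it is
$\sum_{g,\psi}[\,\cdot\,,g\cdot\psi\circ\det]/|C|(g,g)$. By \eqref{eq:rallis} and
\eqref{eq:defL} its image is $c_K\cL_K\mathbf s_0$, up to a unit and a power of
$\pi$. That power is trivial, because the theta series and the quotients in
\eqref{eq:defL} are algebraic. Finally $\Theta\tTheta$ is $A$-linear, up to the
automorphism of $A$ that inverts $C$.
\end{proof}

\subsection{The image of the lift}
Let $\Pi$ be an automorphic representation of $G$ contributing to $\cM$. It has a
base change to $\GL_4(\A_K)$, an isobaric sum of conjugate self-dual discrete
representations, which is compatible with $\Pi$ at split and at unramified places
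\cite{Lab,Shin}. It therefore has a semisimple representation $r_\Pi$ of $G_K$
with the following properties (\cite[Theorem 2.1.1]{BLGGT}, \cite{Ca}). It is
unramified outside $p$, $\Sigma$ and $\fr$. It is crystalline at $p$ with weights
$2-k,0,1,k-1$. It is compatible with the local Langlands correspondence at split
places prime to $p$. It carries a perfect \emph{symmetric} pairing such that
\begin{equation}\label{eq:pairing}
\langle r_\Pi(\gamma)a,\,r_\Pi(\cc\gamma\cc)b\rangle
=\varepsilon(\gamma)\langle a,b\rangle,
\end{equation}
where $\cc$ is a complex conjugation. By the unramified theta correspondence we
may normalize $r_\Pi$ so that $e\Theta$ is equivariant for the eigensystem
$\rho\Psi\oplus1\oplus\varepsilon$.

\begin{proposition}\label{prop:image}
Suppose that $r_\Pi=\rho'\oplus1\oplus\varepsilon$, where $\rho'$ lifts
$\rb\psi_0$ and is ramified at $\fs$, and that
$\det(1-\rho'(\iota_v))\neq0$ for all $v\in P\cup Q$. Then $\Pi^{U_G}$ lies in
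the image of $\tTheta\otimes E$.
\end{proposition}

\begin{proof}
The base change of $\Pi$ is the sum of a cuspidal representation of $\GL_2$ and
the trivial representation of $\GL_2$. Hence the partial standard $L$-function of
$\Pi$ has a pole at $s=3/2$. Such a pole implies that $\Pi$ has a non-zero theta
lift to the unitary group of some skew-Hermitian plane $V'$
(\cite[\S\S9--10]{Ya}, see also \cite{Wu}). The lift is cuspidal because
$\Pi_\infty$ is non-trivial.

The highest weight $(m,0,0,-m)$ forces $V'$ to have signature $(1,1)$ at
infinity. At an inert place the Satake parameter shows that $\Pi_v$ is the lift
of a spherical representation of $H_v$. By the conservation relation \cite{SZ},
$V'_v$ is then split. By the product formula $V'$ is split at $\fr$ as well, so
its group is $H$. Thus no $\Pi$ as in the statement is orthogonal to the lifts
from $H$. The span of these $\Pi$ is therefore a sum of lifts $\theta(\sigma)$,
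each irreducible by Howe duality. By \eqref{eq:rallis}, which holds for each such
$\sigma$, it suffices to show that
$\dim\theta(\sigma)^{U_G}\le\dim\sigma^{U_H}$.

This is clear at the unramified places outside $\Sigma$. The central character of
$\sigma$ has $p$-power order, so $\sigma$ is a twist, unramified at $\fr$, of the
restriction of a Hilbert newform with residual representation $\rb$. By
admissibility every lift of $\rb$ is unramified at $\fr$. Hence $\sigma_\fr$ is
spherical, and $U_{G,\fr}$ is special, so the inequality holds at $\fr$. At
$v\in\Sigma$ the representation $\theta(\sigma_v)$ is induced from the trivial
representation of $\GL_2$ and from $\sigma_v$, up to duality \cite{Mi}. For
$v\in P\cup Q$ both characters in the cuspidal support of $\sigma_v$ are
ramified. Only one double coset then contributes invariants, and it contributes
$\sigma_v^{U_H}$. At $\fs$, $\sigma_\fs$ is an unramified twist of the Steinberg
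representation, and both dimensions are $1$.
\end{proof}

\section{Theta series modulo $p$}\label{sec:theta}

In this section we show that the image of $\Theta$ is large. This takes the place
of the hypothesis on auxiliary $L$-values in \cite{Br}.

\subsection{Toric periods}
Let $B_0$ be a totally definite quaternion algebra, $L\subset B_0$ a CM quadratic
extension and $T=L^\times/F^\times$. Let $\fl$ be an unramified prime of degree
one, split in $L$, above a prime $\ell\nmid2p$. Let $T^c$ be the maximal compact
subgroup of $T(\A_f^\fl)$. Then
$T(F)\backslash T(\A_f)/T^c\cong\mathcal G_0\times\Z_\ell$ with $\mathcal G_0$
finite. We give volume $1$ to $T^c$ and to the maximal pro-$\ell$ subgroup of
$T(F_\fl)$.

Let $\varphi\neq0$ be a smooth $\F$-valued Hecke eigenform on
$B_0^\times/F^\times$ whose Galois representation is irreducible on $G_L$. By
strong approximation,
\begin{equation}\label{eq:noSL2}
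\text{no non-zero combination of translates of $\varphi$ is fixed by an
$\SL_2(F_v)$, $v\nmid p$.}
\end{equation}

\begin{lemma}\label{lem:CV}
Let $\nu_0$ be a smooth $\F$-valued character of $[T]$ such that $\varphi$
transforms under $T^c$ by $\nu_0^{-1}$. For every character $\chi$ of the
quotient $\Z_\ell$ of large enough order there is $b\in B_{0,\fl}^\times$ with
$\int_{[T]}\varphi(tb)\nu_0\chi(t)\,dt\neq0$.
\end{lemma}

\begin{proof}
Identify $t\in T(F_\fl)=\Q_\ell^\times$ with $\diag(t,1)$, and write $n(\cdot)$
for upper unipotent matrices. By \eqref{eq:noSL2}, some translate of $\varphi$ is
fixed by $n(\Z_\ell)$ but not by $n(\ell^{-1}\Z_\ell)$. Fix a large $r$. Taking
components and translating by $\Z_\ell^\times$, we get for each character $a$ of
$\ell^{-r}\Z_\ell/\Z_\ell$ of order $\ell^r$ a non-zero vector $\varphi_a$. It is
fixed by $1+\ell^r\Z_\ell$, and $n(\ell^{-r}\Z_\ell)$ acts on it by $a$. We may
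assume that all $\varphi_a$ and $\nu_0$ take values in a finite field $\F_1$ whose
$\ell$-power roots of unity are exactly $\mu_{\ell^r}$.

Let $\chi$ have conductor $\ell^j$ with $j$ large, and put $b_j=n(\ell^{-j})$.
Since $tb_j=b_j\,n((t-1)\ell^{-j})\,t$, there is an $a$ for which
$\varphi_a(tb_j)\nu_0\chi(t)$ is invariant under $1+\ell^{j-r}\Z_\ell$. Suppose
that its integral vanishes. Multiply by $\chi(t_0)^{-1}$ and take the trace to
$\F_1$. Only the $t$ with $\chi(t/t_0)\in\mu_{\ell^r}$ survive, so
\begin{equation}\label{eq:trace}
\sum_{s\in\mathcal G_0}\nu_0(s)\varphi_a(st_0b_j)=0\qquad\text{for all $t_0\in T(\A_f)$}.
\end{equation}

Representatives of $\mathcal G_0$ are distinct modulo $T(F)T(\A_f^\fl)$. Indeed,
if $s_\fl=1$ and a power of $s$ lies in $T(F)T^c$, then that power lies in $T^c$,
and hence so does $s$. Under this condition the theorem of Cornut and Vatsal
\cite[Corollary 2.10]{CV} says the following. For large $j$ the tuple
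$(st_0b_j)_s$, in the product of the class sets of any fixed level, takes every
value whose reduced norms are those of some $(st_0)_s$. Varying one coordinate in
\eqref{eq:trace}, we see that $\varphi_a$ is constant on each fibre of the
reduced norm lying over a norm from $L$. It is then zero on these fibres, because
$a\neq1$. So $\varphi_a$ equals minus its twist by the character of $L/F$, which
contradicts irreducibility on $G_L$.
\end{proof}

We will arrange the hypothesis on $T^c$ one place at a time, as follows.
\begin{enumerate}
\item[(a)] Let $v\nmid p$ split in $L$, and give volume $1$ to the maximal
pro-$q_v$ subgroup of $T(F_v)$. By \eqref{eq:noSL2} the translates of $\varphi$
span a space containing an irreducible generic representation. Its Kirillov model
contains $C_c^\infty(F_v^\times)$ \cite{Vi}. So some translate of $\varphi$ has
non-zero integral against $\nu_0$ over the units.
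\item[(b)] Let $v$ ramify in $L$, with $\nu_0$ unramified and $\varphi$
spherical. If $t$ is a uniformizer of $L_v$, then
$\varphi+\nu_0(t)t\varphi\neq0$. Otherwise $\varphi$ would be fixed by two
adjacent maximal compact subgroups.
\item[(c)] Let $v$ be inert, with $q_v^2\not\equiv1$, $\varphi$ spherical and
$\nu_0$ of conductor $v$. For the same reason the translates of $\varphi$ to the
neighbouring vertices span a space containing the Steinberg representation of
$\PGL_2(\F_{q_v})$. This contains every non-trivial character of the non-split
torus.
\item[(d)] A form with values in $\bigotimes\mathrm{Sym}^{j}$, $j<p$, is paired
with a weight vector for $T$ at $p$. The result is non-zero because this
representation is irreducible modulo $p$.
\end{enumerate}
The resulting period is a sum of values of $\varphi$ with integral coefficients.
By duality it is given by an integral form, which we call a \emph{toric cycle}.

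\subsection{Products of CM forms}
We use the theta lift from $B_0^\times\times B_0^\times$ to $\GL_2$ in the form
given in \cite{YZZ}. Its kernel is built from a Schwartz function
$\phi'(\bx,u)$ on $B_0(\A)\times\A^\times$, which we take to be $\OO$-valued and
invariant under the central units. The lift of a pair of forms has Fourier
coefficients $\langle T_{\phi',a}\varphi,\varphi'\rangle$, where $T_{\phi',a}$ is
the Hecke operator given by $b\mapsto\phi'(ab,a^{-1}\Nm(b)^{-1})$. If $\varphi'$
is a toric cycle for $L$, the sum over $u$ unfolds against $L^\times$. What
remains is one term for each class of $u$ modulo norms from $L$, and each term is
an integral of ordinary theta series of the Hermitian $L$-plane $B_0$.

We now make some auxiliary choices. If $d$ is odd, let $\fw$ be a prime inert in
$K$ with $q_\fw^2\not\equiv1$. Let $\beta$ be a character of
$\F_{q_\fw^2}^\times/\F_{q_\fw}^\times$ with $\beta^2\neq1$. By Lemma
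\ref{lem:fields} choose an admissible $K_0$ in which $Q$ splits and $\fs,\fw$ are
inert, and whose ramified prime $\fr_0\notin\Sigma$ splits in $K$. Let
$\fl\notin\Sigma$ be as above, split in $KK_0$, with $\ell^2\not\equiv1$.

Choose Hecke characters $\psi_1,\psi_2$ of $K_0$ that extend the quadratic
character of $K_0/F$ and have infinity types $(z/|z|)^{2k-5}$ and $z/|z|$. We
take them unramified outside $\fr_0,\fw,\fl$, tame at $\fr_0$, and equal to
$\beta$ and $\beta^{-1}$ on the units at $\fw$. This is possible because nothing
is required at $\fl$. Twist them by anticyclotomic characters $\chi_1,\chi_2$ of
$\ell$-power order such that $\chi_1$, $\chi_2$ and $\chi_1\chi_2^{\pm1}$ all
have large order. Let $\pi_1,\pi_2$ be the associated representations of
$\PGL_2(\A)$, of weights $2k-4$ and $2$. Put
$\Sigma_1=Q\cup\{\fs,\fr_0,\fl\}$. Call a vector in $\pi_i$ \emph{allowed} if it
is integral, spherical outside $\Sigma_1\cup\{\fw\}$, and fixed by the principal
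congruence subgroup of level $\fw$.

\begin{proposition}\label{prop:products}
There is a form $s_1$ of level $U$, whose localization generates $xS$, that is a
sum of products $g_1g_2$ of allowed vectors $g_i\in\pi_i$.
\end{proposition}

\begin{proof}
Write $B=K_0\oplus K_0\mathbf j$, with $\mathbf j$ a unit at $p$. Away from
$\fr_0$ use maximal orders compatible with this decomposition. Put
$\nu=\psi_1\psi_2$ and $\nu'=\psi_2/\psi_1$. Their infinity types are weights of
$\mathrm{Sym}^{2k-4}$. Apply Lemma \ref{lem:CV} to the eigenforms in the
reductions of $\mathcal B$ and of its dual. Here we use (a) at $Q$, (b) at
$\fr_0$, (d) at $p$, and (c) at $\fw$ for $\nu'$. We obtain toric cycles for
$\nu$ and $\nu'$ that pair non-trivially with these eigenforms. By Proposition
\ref{prop:RT} their localizations generate $\mathcal B$ and its dual.

Let $s_1$ be Eichler's theta series of the two cycles, that is, the lift for
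which $T_{\phi',a}$ is the usual Hecke operator at level $U$. Since
$\mathcal B\cong\T^\new$, its localization generates $\Hom(\T^\new,\OO)=xS$.

The pair $(t,t')$ acts on $K_0\oplus K_0\mathbf j$ by $(t/t',t/\overline t')$.
This identifies $(K_0^\times)^2/F^\times$ with the group of pairs of equal norm,
and identifies $\nu\otimes\nu'$ with $\psi_1\otimes\psi_2$. The polynomial at
infinity is a unit times a monomial of degrees $2k-5$ and $1$ in the two
components. Absorb the translations defining the cycles into $\phi'$. Then split
$\phi'$ according to the norm class of $u$ at $\fr_0$, and write each piece as a
sum of products of $\OO$-valued functions on the two summands. After unfolding,
$s_1$ is a sum of products of two binary theta series, integrated over $[U(1)]$
against $\psi_1$ and $\psi_2$. The map $U(1)^2\to T^2$ is an isogeny of degree
$2$, so the measures agree up to a unit and the two factors are integral vectors
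of $\pi_1$ and $\pi_2$.

They are spherical outside $\Sigma_1\cup\{\fw\}$. At $\fw$ the translation in (c)
replaces the maximal order $\cR$ by a lattice between $\varpi_\fw\cR$ and $\cR$,
with the form $\Nm/\varpi_\fw$. The binary functions are therefore functions on
$\OO_{K_0}/\fw$, and these have level $\fw$.
\end{proof}

Let $B'$ be the totally definite quaternion algebra ramified at no finite place
other than $\fw$. It contains $K$, and $V\cong B'\oplus B'$ as Hermitian spaces.
Fix a maximal order $\cR'\supset\OO_K$.

\begin{proposition}\label{prop:span}
Let $g_i\in\pi_i$ be allowed and let $\xi:C\to\OO$. Then
$g_1g_2\cdot(\psi_0\xi)\circ\det$ is an $\OO$-linear combination of theta series
of $V$ whose Schwartz functions have the following shape:
\begin{itemize}
\item at $\Sigma_1$ they are arbitrary $\OO$-valued functions;
\item at $P$ they are invariant under $\SL_2(\OO_v)$;
\item at $\fw$ they are functions on $(\cR'^\vee/\cR')^2$;
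\item elsewhere they are $G_v$-translates of $1_{\Lambda_v}$.
\end{itemize}
\end{proposition}

\begin{proof}
We first note that $\pi_{i,v}$ is irreducible modulo $p$ for $v\in\Sigma_1$, by
the classification in \cite{Vi}. At $Q$ and $\fl$ it is a principal series, and
the ratio of its two characters has large $\ell$-power order on Frobenius or on
inertia. At $\fs$ and $\fr_0$ it is supercuspidal, or a principal series whose
ratio is a non-trivial quadratic character, and $q_v^2\not\equiv1$. Similarly the
vectors of level $\fw$ form a cuspidal representation of $\GL_2(\F_{q_\fw})$,
which stays irreducible. The residual representations of $\pi_1$ and $\pi_2$ are
irreducible and unramified at $\fr$, so they are irreducible on $G_K$.

The transfers of $\pi_1$ and $\pi_2$ to $B'$ both contain $\beta^{\pm1}$ on
$K_\fw^\times/F_\fw^\times$. Take a finite order character $\nu$ of
$[K^\times/F^\times]$, unramified outside $\fw$ and $\fl$ and equal to $\beta$ at
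$\fw$. Apply Lemma \ref{lem:CV}, with (a) at $\Sigma\cup\{\fr_0\}$, (b) at $\fr$,
and the vector of weight zero in (d). After twisting $\nu$, we obtain integral
vectors $\varphi_1,\varphi_2$ in the two transfers, spherical outside
$\Sigma_1\cup\{\fw\}$. The period of $\varphi_1$ for $\nu$ is a unit of $\OO$,
and the period of $\varphi_2$ for $\nu^{-1}\Psi$ is a unit of the local ring
$\OO[C]$.

Consider the lifts of $\varphi_i$ paired with its toric cycle. Let $\phi'$ be
arbitrary at $\Sigma_1$ and standard outside $\Sigma_1\cup\{\fw\}$. At $\fw$ let
it be a function of $\bx\in\cR'^\vee/\cR'$ and of $u\in\F_{q_\fw}^\times$. These
lifts are allowed vectors (with coefficients in $\OO[C]$ for $i=2$). Their span
is stable under $\GL_2(F_v)$ for $v\in\Sigma_1$ and under $\GL_2(\OO_\fw)$. If
$\phi'$ has small support, one of the operators $T_{\phi',a}$ is the identity
away from $\fw$ and translation by a uniformizer of $B'_\fw$ at $\fw$.
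Translating $\varphi_i$ back, we get a lift with a unit Fourier coefficient. By
irreducibility and Nakayama's lemma, every allowed vector is such a lift.

Now restrict to $H$. Only one class of $u$ modulo norms contributes, because $u$
is a unit at the inert places and only $\fr$ ramifies. Unfolding shows that
$g_1\cdot\nu\circ\det$ and $g_2\cdot(\nu^{-1}\Psi)\circ\det$ are integral
combinations of theta series of the Hermitian plane $B'$. (With the opposite
convention for the torus action, invert the characters.) Their polynomials are
harmonic of bidegrees $(m,m)$ and $(0,0)$. Hence $g_1g_2\cdot\Psi\circ\det$ is an
$\OO[C]$-combination of theta series of $V$, and we take its coefficients. The
Schwartz functions have the stated shape. For the last item, note that the even
unimodular $\OO_K$-lattices in $V_v$ form one $G_v$-orbit.
\end{proof}

\subsection{Lowering the level}
We need an elementary remark at split places. Let $\cR$ be $M_2(\OO_v)$ or its
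Iwahori order. Two generators of a cyclic $\cR$-module differ by a unit. So an
$\cR^\times$-invariant function on a finite $\cR$-module depends only on the
submodule generated by its argument. By M\"obius inversion,
\begin{equation}\label{eq:moebius}
\parbox{0.82\textwidth}{the $\cR^\times$-invariant $\OO$-valued Schwartz
functions on $M_{2\times4}(F_v)$ are spanned by the characteristic functions of
$\cR$-lattices.}
\end{equation}

Let $\mathcal Z\subset\cN$ be spanned by the theta series whose Schwartz
functions are $\OO$-valued and $U_{H,v}$-invariant at $v\in\Sigma$, and are
translates of $1_{\Lambda_v}$ elsewhere. By \eqref{eq:moebius}, $\mathcal Z$ is
stable under all Hecke operators at split places prime to $p$.

Average the expressions in Proposition \ref{prop:span} over $U_H$. This is
possible integrally, because $U_{H,v}$ has pro-order prime to $p$ at $\Sigma_1$
and $\fw$, and so does $U_{H,v}/\SL_2(\OO_v)$ at $P$. At $\fr_0$ and $\fl$ we get
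translates of $1_{\Lambda_v}$ by \eqref{eq:moebius}. At $\fw$ we get a function
on a split Hermitian plane over $\F_{q_\fw^2}$ that is invariant under
$H(\OO_\fw)$. It is supported on isotropic vectors and invariant under scalars.
It is therefore a combination of the characteristic functions of the isotropic
lines and of $\{0\}$. The former are invariant and the latter is not, so only the
lines occur, and they correspond to unimodular lattices. Thus
$s_1\cdot(\psi_0\xi)\circ\det\in\mathcal Z$ for all $\xi$, and so
\[
x\bS+xw\bS\subset\mathcal Z .
\]

It remains to pass to the functions $\phi_v$ at $\Sigma$. Let $v\in P\cup Q$. A
matrix of rank at most one is Iwahori-equivalent to a matrix with a zero row, and
such a matrix is fixed by $\delta_1$ or $\delta_2$. Hence $\tau_v$ carries
$U_{H,v}$-invariant functions to functions supported on matrices of rank two.
These are spanned by $G_v$-translates of $\phi_v$. Indeed, the translates include
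the characteristic functions of the sets $U_{H,v}h\,(X_0+\mathcal X\,|\,1_2)$,
for every $h$ and $X_0$ and arbitrarily small lattices $\mathcal X$, and
similarly in the other charts of the Grassmannian.

At $\fs$ the lattices in \eqref{eq:moebius} are $\Lambda_1\oplus\Lambda_2$ with
$\varpi_\fs\Lambda_1\subset\Lambda_2\subset\Lambda_1$. Partition the non-zero
vectors of $\Lambda_2/\varpi_\fs\Lambda_1$ into lines. This shows that the
invariant functions are spanned by $G_\fs$-translates of two functions. The first
is the characteristic function of $\Lambda_1\oplus\varpi_\fs\Lambda_1$, which
gives $\fs$-old forms. The second, $\phi''$, is the characteristic function of
the $\bx\in\Lambda_1\oplus\Lambda_1$ such that $\bx_2$ reduces to a generator of
a given line. We have $(1-q_\fs^{-2}\mathbf U_\fs)\phi''=\phi_\fs$. This operator
is invertible on the new parts of $\bS$ and $w\bS$, because $q_\fs^4\not\equiv1$.
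Finally the monodromy operator preserves $\Theta(\cM)$ and removes the old forms.
We have proved the following.

\begin{theorem}\label{thm:span}
The image $\Theta(\cM)$ contains $\tau x^2\bS$ and $\tau x^2w\bS$.
\end{theorem}

\section{Generalities on Selmer groups}\label{sec:selmer}

In this section we define the Selmer determinants and choose Taylor-Wiles primes
that make them generic.

Put $M=\rb(-1)$ and $M'=\rb(1)=\Hom(M,\F(1))$. Let $\mathcal T$ be
$\rho\eta(-1)$ over $\T$, or $\Ind_K^F\rho\Psi(-1)$ over $A$. Since $k>3$, zero
is not a Fontaine-Laffaille weight of $M$ or $M'$. So at $v\mid p$ the groups
$H^0$ and $H^2$ vanish and $H^1(F_v,\mathcal T)$ is free. The Fontaine-Laffaille
extensions form a free summand $H^1_f$ of half its rank, compatible with base
change and with the condition of \cite[\S4]{BK}.

Let $\Sigma_0$ be a finite set containing the places above $p$ and the ramified
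places. The Selmer complex is the mapping fibre of
\[
R\Gamma(G_{F,\Sigma_0},\mathcal T)\to
\bigoplus_{v\mid p}(H^1(F_v,\mathcal T)/H^1_f)[-1].
\]
It is perfect, of amplitude $[1,2]$ because $\rb$ is irreducible, and of Euler
characteristic zero because $\rb$ is odd. Hence it is given by a square matrix
with entries in the maximal ideal. For a module $N$, the Selmer group of
$\mathcal T\otimes N$ is the kernel of this matrix on $N$. The local cohomology
of the residual representation vanishes at $Q$, at $\fs$, and at the ramified
primes of admissible fields, so these places do not affect the complex.

Let $\cD_\eta\in\T$ be the determinant for $\rho\eta(-1)$, with $\Sigma_0$
minimal. Let $\cD_K\in A$ be the determinant for $\Ind_K^F\rho\Psi(-1)$, with
$P\subset\Sigma_0$. Then
\begin{gather}
\ord_\varpi\cD_\eta(f)=\len H^1_f(F,W_f(1-k)\otimes\eta),\label{eq:length}\\
\cD_K(\psi_0)\sim\cD_\eta\cD_{\eta\epsilon}\prod_{v\in P}\cE_v^2 .\label{eq:Dfactor}
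\end{gather}
The second formula holds because allowing ramification at $v$ adds the complex
$\Fr_v-1$ on $\mathcal T(-1)$.

Fix admissible fields $K,K'$ with characters $\epsilon,\epsilon'$ and ramified
primes $\fr,\fr'$, such that $\fr$ splits in $K'$. Suppose that $\fs$ splits in
$KK'$. We consider two cases.
\begin{enumerate}
\item[(I)] $\fg=\ad^0\rb$, and $\mathbb M$ runs over the four modules $M\eta$
with $\eta\in\{1,\epsilon,\epsilon',\epsilon\epsilon'\}$.
\item[(II)] $\fg=\ad^0\rb\oplus\F(\epsilon)$ and $\mathbb M=M\oplus M\epsilon$,
where $\F(\epsilon)$ interchanges the summands.
\end{enumerate}
Let $\Sigma_0$ consist of the places above $p$, of $\fr,\fr',\fs$, and in case
(II) of one more prime $\fk$. Let $\widetilde H^i(\mathbb M)$ be the cohomology
of the Selmer complex, and put
\[
X=\widetilde H^1(\mathbb M),\qquad
Y=\ker\Bigl(\widetilde H^2(\mathbb M)\to\bigoplus_{v\in\Sigma_0}H^2(F_v,\mathbb M)\Bigr).
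\]
A class $\mu\in H^1(G_{F,\Sigma_0\cup Q},\fg)$ that is trivial at $\Sigma_0$
defines a first order deformation of $\mathbb M$. The derivative of the matrix of
the Selmer complex along $\mu$ is the Bockstein map $X\to Y$,
$\kappa\mapsto\mu\cup\kappa$.

Let $\Gamma$ be the absolute Galois group of $F(\rb,\mu_{p^n})KK'$. Some central
element of $G_F/\Gamma$ acts on $M\eta$, $M'\eta$ and $\fg(1)$ by $a^{-1}$, $a^3$
and $a^2$, where $a$ generates $\F_p^\times$. As $p\ge7$, these scalars differ
from $1$, and $a^{-1}\neq a^3$. Hence cohomology classes of these modules inject
on restriction to $\Gamma$, and the irreducible modules $M\eta$, $M'\eta$ are
pairwise non-isomorphic. It follows as usual that the values on $\Gamma$ of
independent classes of these modules can be prescribed independently (over the
field of traces of $\rb$).

\begin{lemma}\label{lem:generic}
For every $n$ there is a set $Q$ of Taylor-Wiles primes, split in $KK'$, with
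$q_v\equiv1\bmod p^n$ and with $|Q|$ bounded in terms of $|\Sigma_0|$, such that:
\begin{enumerate}
\item for each $v_0\in Q$, the group $H^1(G_{F,\Sigma_0},\fg(1))$ injects into
$\bigoplus_{v\in Q\setminus\{v_0\}}H^1(F_v,\fg(1))$;
\item every element of $\bigoplus_{\mathbb M}\Hom(X,Y)$ is the Bockstein map of a
class $\mu$ that is trivial at $\Sigma_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\fu=\bigoplus_{\mathbb M}\Hom(X,\mathbb M)$. The tautological class in
$H^1(\fu)$ and the action of $\fg$ on $\mathbb M$ define an extension
$0\to\fu\to\fp\to\fg\to0$ of $G_{F,\Sigma_0}$-modules. Its connecting map is the
cup product above. The Tate dual $\fp'$ of $\fp$ is an extension of
$\fu'=\bigoplus X\otimes\mathbb M'$ by $\fg(1)$, where $\mathbb M'$ is the Tate
dual of $\mathbb M$.

We claim that each non-zero $z\in H^1(G_{F,\Sigma_0},\fp')$ is non-trivial at
infinitely many primes of the required kind. Let $\Gamma'\subset\Gamma$ be the
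kernel of the action on $\fp'$. We first show that $z(\Gamma')$ meets $\fg(1)$
non-trivially. If $z$ comes from $\fg(1)$, this holds because $z|_\Gamma\neq0$
and $\Gamma/\Gamma'$ has no constituent in common with $\fg(1)$. Otherwise write
the image of $z$ in $H^1(\fu')$ as $\sum\kappa_i\otimes\kappa_i'$. Here the
$\kappa_i$ form a basis of $\bigoplus X$, each lying in some $H^1(M\eta)$, and
$\kappa_1'\neq0$. For $\gamma_1,\gamma_2\in\Gamma$ the commutator lies in
$\Gamma'$, and
\[
z([\gamma_1,\gamma_2])=\pm\sum_i\bigl(
\{\kappa_i(\gamma_1),\kappa_i'(\gamma_2)\}-\{\kappa_i(\gamma_2),\kappa_i'(\gamma_1)\}\bigr),
\]
where $\{\,,\}:\mathbb M\times\mathbb M'\to\fg(1)$ is dual to the action of
$\fg$. Choose $\gamma_2$ killed by all the $\kappa_i$ but not by $\kappa_1'$.
Choose $\gamma_1$ killed by $\kappa_i$ for $i\neq1$, with $\kappa_1(\gamma_1)$
suitable. Since $\fg\cdot M\eta=\mathbb M$, the right side can be made non-zero.

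So the span of $z(\Gamma')$ contains an irreducible submodule of $\fg(1)$. Take
$\gamma\in G_{KK'(\mu_{p^n})}$ with $\rb(\gamma)=\diag(a,a^{-1})$. It has no
eigenvalue $1$ on $\fu'$, so the $\gamma$-coinvariants of $\fp'$ are those of
$\fg(1)$. Each irreducible submodule of $\fg(1)$ has non-zero coinvariants. Hence
$z(\gamma'\gamma)\notin(\gamma-1)\fp'$ for some $\gamma'\in\Gamma'$, and the
Chebotarev theorem proves the claim.

Let $Q$ be the union of two disjoint sets, each of which detects all of
$H^1(G_{F,\Sigma_0},\fp')$. Then (1) holds, since $H^0(\fu')=0$. For a module $N$
let $C(N)$ be the mapping fibre of
$R\Gamma(G_{F,\Sigma_0\cup Q},N)\to\bigoplus_{v\in\Sigma_0}R\Gamma(F_v,N)$. By
Poitou-Tate duality, $H^2C(\fp)$ injects into $\bigoplus_{v\in Q}H^2(F_v,\fp)$.
Since $H^2(F_v,\fu)=0$ for $v\in Q$, the map $H^2C(\fu)\to H^2C(\fp)$ is zero.
Thus $H^1C(\fg)\to H^2C(\fu)$ is onto. Finally $H^2C(\mathbb M)$ maps onto $Y$,
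which gives (2).
\end{proof}

\section{Galois arguments}\label{sec:galois}

In this section we deduce a divisibility from the congruences of the lift, and
then patch it to obtain the theorem.

\subsection{The congruence}
We return to the data $K,\Sigma,\psi_0$ of Section \ref{sec:sk}. The letter $j$
denotes an integer bounded in terms of $K$, $\rb$ and $|\Sigma|$, which may
change from line to line.

Let $\T'$ be the algebra generated by the spherical operators at split places,
acting on $\tau\cM$ and localized at $\rb\psi_0\oplus1\oplus\omega$. Let $A'$ be
the image of $A$ in the endomorphisms of $\tau\bS$. We may assume $A'\ne0$, as
Theorem \ref{thm:congruence} is trivial otherwise. By Proposition
\ref{prop:rallis}, $e\Theta$ has finite cokernel. It therefore induces a
surjection $\T'\to A'$, whose kernel we call $J$. Let
$r:G_K\to\GL_4(\T'\otimes E)$ be the product of the $r_\Pi$. Its trace lies in
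$\T'$ and is $\tr\rho\Psi+1+\varepsilon$ modulo $J$.

The ring $\cA=\T'[r(G_K)]$ is a generalized matrix algebra \cite[\S1.4]{BC}. Let
$e_0,e_1,e_2$ be idempotents for $1$, $\omega$ and $\rb\psi_0$, and let
$\cA_{ab}$ be the corresponding modules of entries. Then
$\cA_{ab}\cA_{ba}\subset J$ for $a\neq b$. By \cite[Lemma 1.8.2]{BC} we may
assume that the adjunction for \eqref{eq:pairing} interchanges $e_0$ and $e_1$.
Put
\[
N_2=\cA_{21}/\cA_{20}\cA_{01},\qquad N_0=\cA_{01}/\cA_{02}\cA_{21}.
\]
For an $A'$-module $N$ of finite length, taking matrix entries gives injections
\[
\Hom(N_2,N)\to H^1(K,\rho\Psi(-1)\otimes N),\qquad
\Hom(N_0,N)\to H^1(K,N(-1))
\]
\cite[Theorems 1.5.5, 1.5.6]{BC}. The extensions obtained are pushouts of
quotients of the lattice $\cA e_1$. They are therefore Fontaine-Laffaille at $p$
and unramified outside $p$, $\Sigma$ and $\fr$. The same injections for the other
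pairs of indices, with $N=\F$, show that each $\cA_{ab}$ has at most $j$
generators.

\begin{lemma}\label{lem:fitting}
We have $\cD_K\in\Fitt_{A'}(N_2/J)$ and $\tau^j\zeta\in\Fitt_{A'}(N_0/J)$.
\end{lemma}

\begin{proof}
The first injection shows that $N_2/J$ is a quotient of the cokernel of the
transposed matrix of the Selmer complex. This gives the first statement.

For the second, let $b(\gamma)$ be the image of $e_0r(\gamma)e_1$ in $N_0/J$. The
pairing \eqref{eq:pairing} is symmetric and $e_1$ has rank one, so adjunction is
the identity on $e_0\cA e_1$. This says that
$b(\gamma)=\varepsilon(\gamma)b(\cc\gamma^{-1}\cc)=-b(\cc\gamma\cc)$. Hence the
classes in $H^1(K,N(-1))$ are fixed by $\cc$ and come from $H^1(F,N(-1))$. They
are trivial at $\fr$ and $\fs$, since $q_v^2\not\equiv1$ there. They are trivial
at $p$, since the Fontaine-Laffaille condition for $N(-1)$ is zero.

Let $v\in P\cup Q$ and let $\Pi$ contribute to $\tau\cM$. Then $\Pi_v$ is induced
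from a spherical representation of $\GL_2$ and a representation whose cuspidal
support consists of two tamely ramified characters. Hence the characteristic
polynomial of $r(\iota_v)$ is $(X-1)^2\mathcal P(X)$, and
$(r(\iota_v)-1)\mathcal P(r(\iota_v))=0$. Since $\mathcal P(1)\sim\tau_v$ in
$A'$, we get $\tau_vb(\iota_v)=0$.

The quotient of $N_0/J$ by the elements $b(\iota_v)$ thus gives classes that are
unramified everywhere and trivial at $p$. By global duality it is a quotient of
$H^2(\OO_F[1/p],\Z_p(2))\otimes A'$. The group $H^2(\OO_F[1/p],\Z_p(2))$ has
order $\sim\zeta$ by \cite{Wi}, and the lemma follows.
\end{proof}

Lift the two elements of the lemma to $t_2\in\Fitt(N_2)$ and $t_0\in\Fitt(N_0)$.
We have
\[
t_0\,\cA_{20}\cA_{01}\subset\cA_{20}\cA_{02}\cA_{21}\subset J\cA_{21}.
\]
So $t_0$ kills the kernel of $\cA_{21}/J\to N_2/J$, and $t_0^jt_2$ maps into
$\Fitt(\cA_{21}/J)$. Lift its image to $\Fitt(\cA_{21})$ and multiply by $t_0$.
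The result kills both $\cA_{21}$ and $\cA_{01}$. We may also exchange the indices
$0$ and $2$ in this argument. Thus each of
\begin{equation}\label{eq:two}
\tau^j\zeta^j\cD_K,\qquad \tau^j\zeta\cD_K^j
\end{equation}
is the image in $A'$ of an element $t\in\T'$ that kills $\cA_{21}$ and
$\cA_{01}$.

Suppose that $t$ is non-zero on $\Pi$. Then the line cut out by $e_1$ is stable
under $r_\Pi$. By semisimplicity and \eqref{eq:pairing},
$r_\Pi=\rho'\oplus\xi\oplus(\xi^{\cc})^{-1}\varepsilon$, where $\rho'$ lifts
$\rb\psi_0$ and $\xi$ lifts $1$. By Fontaine-Laffaille theory $\xi$ is unramified
at $p$, so it has finite order. The Jacquet-Shalika bound shows that the base
change of $\Pi$ is not generic. As $\rb$ is irreducible, it must have a
one-dimensional representation of $\GL_2$ as a summand, and so
$\xi^{\cc}=\xi^{-1}$.

The elements $\tr(e_0r(\gamma))$ and $\tr(e_2r(\gamma))$ of $\T'$ specialize to
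$\xi(\gamma)$ and $\tr\rho'(\gamma)$ on such $\Pi$. In $A'$ they become $1$ and
$\tr\rho\Psi(\gamma)$. We can therefore multiply $t$ by three further elements of
$\T'$.
\begin{itemize}
\item The element $\prod_{v\in P\cup Q}\det(1-\rho'(\iota_v))$ has image
$\sim\tau$. Where it is non-zero, $\xi$ is unramified at $P\cup Q$. It is then
unramified everywhere, because $q_\fs,q_\fr\not\equiv1$.
\item The sum of $\xi(\gamma)$ over representatives of the minus part of the
$p$-class group has image $h_K$. Where it is also non-zero, $\xi=1$.
\item The element $\tr\rho'(\gamma_0)(\rho'(\iota_\fs)-1)$ has image $\sim x$.
Where it is non-zero, $\rho'$ is ramified at $\fs$.
\end{itemize}
Call the product $t'$. It is non-zero only on representations to which
Proposition \ref{prop:image} applies.

By Theorem \ref{thm:span} there is $\Phi_0$ in the localization of $\tau\cM$ with
$\Theta\Phi_0=\tau^2x^2\mathbf s_0$. By Proposition \ref{prop:image} we have
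$t'\Phi_0=\tTheta\lambda$ for some $\lambda:\cN\to E$. Since $t'\Phi_0$ is
integral, $\lambda$ is integral on $\Theta(\cM)$, and hence on $\tau x^2w\bS$.
The ideal $(\tau x^2)$ is preserved by inverting $C$. Proposition
\ref{prop:rallis} now gives
$\tau x^2\,\Theta(t'\Phi_0)\in c_K\cL_K\bS$. Inserting the two values
\eqref{eq:two}, we obtain the following theorem.

\begin{theorem}\label{thm:congruence}
There is an integer $j$, bounded in terms of $K$, $\rb$ and $|\Sigma|$, such that
$c_K\cL_K$ divides both $c_K(x\tau\zeta)^j\cD_K$ and $c_K(x\tau\cD_K)^j$ in $A$.
\end{theorem}

\subsection{Patching}\label{sec:patching}
Fix $K,K'$ as in Section \ref{sec:selmer}. Choose $n_0$ larger than the sum of
the valuations of the four values $L_{\alg}(k,f,\eta)$. If $d$ is odd, choose
$\fs$ split in $KK'$ with $y(f)\equiv0\bmod\varpi^{n_0}$. To do so, take an
element of $G_{KK'}$ with image $\diag(-1,-a^2)$ under $\rb$, where $a$ generates
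$\F_p^\times$; note that $a^8\neq1$. Replace it by its prime-to-$p$ part, on
which $\rho_f(2-k)$ has the eigenvalue $-1$, and apply the Chebotarev theorem.

For each $n$ let $Q_n$ be given by Lemma \ref{lem:generic}. In case (I) we put
$A_n=\T^\new$, and apply Theorem \ref{thm:congruence}, specialized at
$\Psi=\psi_0$, to the three triples
\begin{equation}\label{eq:triples}
(K,\eta,P)=(K,1,\emptyset),\quad(K',1,\emptyset),\quad(K',\epsilon,\{\fr\}).
\end{equation}
In case (II) we put $A_n=\T^\new[C]$ and use the triple $(K,1,\{\fk\})$. Here
$\fk=\fk_n$ is a prime, specified in \S\ref{sec:equality}, that splits in $K$ and
for which $q_\fk\equiv1\bmod p^n$ and $\rb(\Fr_\fk)$ is a non-trivial unipotent
element. We then write $\cE=\cE_\fk$ and $z=\Psi(\iota_\fk)-1$.

Fix a non-principal ultrafilter, and let $A_\infty$ be the inverse limit over $i$
of the ultraproducts of the rings $A_n/\mathfrak m^i$. The same construction
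applied to $\OO$ gives a complete discrete valuation ring $\OO_\infty$ with
uniformizer $\varpi$. By Lemma \ref{lem:generic}(1) and the Greenberg-Wiles
formula, $\T^\new$ has $|Q_n|$ generators over $\OO$, and in case (II) the group
$C$ has $|Q_n|+1$ generators. The ring $\T^\new$ is free of fixed rank over
$\OO[\prod_{v\in Q_n}\Delta_v]$, and $C$ contains
$\Delta_\fk\times\prod_{v\in Q_n}\Delta_v$. Comparing dimensions as in the
Taylor-Wiles method, $A_\infty$ is a power series ring over $\OO_\infty$. In
particular it is factorial. All our elements, matrices and divisibilities pass to
$A_\infty$, because $j$ is bounded.

By Lemma \ref{lem:generic}(1) and Poitou-Tate duality, a global class for $\fg$
can be given arbitrary components at $\Sigma_0$. Moreover, for each $v\in Q_n$
some class for $\ad^0\rb$ is trivial at $\Sigma_0$ and ramified at $v$. Hence
$\varpi$, $x$, and in case (II) also $\cE$ and $z$, are part of a regular system
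of parameters. This remains true if we add any one $t_v$. By Lemma
\ref{lem:generic}(2) it also remains true if we add instead all the entries in
the rows of the Selmer matrices that correspond to $Y$.

Let $\overline A_\infty$ be the quotient of $A_\infty$ by $x$ and, in case (II),
by the augmentation ideal of $C$. It is again a power series ring. It receives
the elements $\cL_\eta$, since it is a limit of quotients of $\T^\old$.
Evaluation at $f$ defines a homomorphism
\[
\mathrm{ev}_f:\overline A_\infty\to\OO_\infty/\varpi^{n_0}
\]
that kills every $t_v$ but does not kill $\cL_\eta\cL_{\eta\epsilon}$.

\begin{corollary}\label{cor:patched}
For each of our triples, if $\varpi\nmid\cD_K$ in $A_\infty$, then
$c_K\cD_K=(c_K\cL_K)\mathcal Q$ for some $\mathcal Q\in A_\infty$. In
$\overline A_\infty$ we have
$\cD_\eta\cD_{\eta\epsilon}\sim\cL_\eta\cL_{\eta\epsilon}\mathcal Q$. (Here $K$
and $\epsilon$ stand for the field of the triple and its character.)
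\end{corollary}

\begin{proof}
By Lemma \ref{lem:factor}, the image of $c_K\cL_K$ in $\overline A_\infty$ is
$c_K\cL_\eta\cL_{\eta\epsilon}$ up to a unit, times $\cE^2$ in case (II). It is
non-zero, and it is not divisible by any $t_v$, as we see by applying
$\mathrm{ev}_f$. Each prime factor of $x\tau$ maps in $\overline A_\infty$ either
to zero (the factors $x$ and $z$) or to a unit multiple of some $t_v$. So
$c_K\cL_K$ is coprime to $x\tau$. By Theorem \ref{thm:congruence} it divides
$c_K\gcd(\zeta^j\cD_K,\cD_K^j)$, which is $c_K\cD_K$. The last statement follows
from \eqref{eq:Dfactor} on cancelling $c_K$ and $\cE^2$.
\end{proof}

\subsection{The lower bound}
In case (I) we have $Y=\widetilde H^2$. The entries of the four Selmer matrices,
together with $\varpi$ and $x$, are therefore part of a regular system of
parameters. So the $\cD_\eta$ are prime to $\varpi$ and pairwise coprime in
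$\overline A_\infty$. The three triples \eqref{eq:triples} give
\[
\cL_1\cL_\epsilon\mid\cD_1\cD_\epsilon,\qquad
\cL_1\cL_{\epsilon'}\mid\cD_1\cD_{\epsilon'},\qquad
\cL_\epsilon\cL_{\epsilon\epsilon'}\mid\cD_\epsilon\cD_{\epsilon\epsilon'}.
\]
Hence $\cL_1\mid\cD_1$ and $\cL_\epsilon\mid\cD_\epsilon$. Applying
$\mathrm{ev}_f$ and \eqref{eq:length}, we get
\begin{equation}\label{eq:lower}
\ord_\varpi L_{\alg}(k,f,\eta)\le\len H^1_f(F,W_f(1-k)\otimes\eta),
\qquad\eta=1,\epsilon.
\end{equation}

\subsection{Equality}\label{sec:equality}
For $\eta=1,\epsilon$ let $r_\eta$ be the dimension of $H^1_f(F,M\eta)$, and put
$r=r_1+r_\epsilon$. If $r=0$, both sides of \eqref{eq:lower} vanish. So suppose
that $r>0$, and fix a non-zero $\kappa_1\in H^1_f(F,M\eta_1)$ for one of the two
characters $\eta_1$.

By the independence noted before Lemma \ref{lem:generic}, we can choose $\fk$ as
in \S\ref{sec:patching} so that $\kappa_1$ is non-trivial at $\fk$, while all of
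$H^1_f(F,M')$ and $H^1_f(F,M'\epsilon)$ is trivial there. By Poitou-Tate duality,
$X$ is obtained from $H^1_f(F,M)\oplus H^1_f(F,M\epsilon)$ by adding one class
$\kappa^\eta$ ramified at $\fk$ for each $\eta$. The quotient
$\widetilde H^2/Y$ is $H^2(F_\fk,M)\oplus H^2(F_\fk,M\epsilon)$. So the Selmer
matrix has size $r+2$, with two local rows and $r$ rows corresponding to $Y$.

Let $D$ be the determinant of the linear part of this matrix modulo $\varpi$. The
local rows are given by the cup product
\[
\pm\bigl(\mu(\Fr_\fk)\kappa(\iota_\fk)-\mu(\iota_\fk)\kappa(\Fr_\fk)\bigr)
\in M/(\Fr_\fk-1)M.
\]
Here $\kappa(\iota_\fk)$ lies in the fixed line of $\Fr_\fk$, which equals
$(\Fr_\fk-1)M$. The component of $\mu$ in $\ad^0\rb$ is unramified. It contributes
$\kappa(\iota_\fk)$ times the lower left entry of $\mu(\Fr_\fk)$, and this entry
is the linear part of $-\cE$. The component in $\F(\epsilon)$ contributes
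$z\kappa(\Fr_\fk)$ to the other row. The local rows thus consist of linear forms
in $\cE$ and $z$. Up to non-zero scalars, their minor on
$(\kappa^1,\kappa^\epsilon)$ is $\cE^2-az^2$ for some constant $a$, and their
minor on $(\kappa^{\eta_1},\kappa_1)$ is $\cE z$. So the greatest common divisor
$D_0$ of their $2\times2$ minors has degree at most one.

The entries of the other $r$ rows are independent variables. Over the field of
rational functions in $\cE$ and $z$, a change of columns turns $D$ into a
multiple of a generic $r\times r$ determinant, which is irreducible. By Gauss's
lemma, $D=D_0D_1$ with $D_1$ irreducible.

On the tangent space of $\overline A_\infty$ the matrix is block diagonal, and
$D$ restricts to $\cE^2\det(X_1)\det(X_\epsilon)$, where $X_\eta$ is a generic
$r_\eta\times r_\eta$ matrix independent of $\cE$. This has three consequences.
First, $D\neq0$, so $D$ is the leading form of $\cD_K$ modulo $\varpi$ and
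Corollary \ref{cor:patched} applies. Second, by \eqref{eq:Dfactor} the leading
form of $\cD_1\cD_\epsilon$ in $\overline A_\infty$ is
$\det(X_1)\det(X_\epsilon)$, which is prime to $\cE$. Third, each irreducible
factor of $D$ restricts to a non-zero multiple of $\cE$. For $D_0$ this holds
because it divides $\cE^2-az^2$, and for $D_1$ because $\deg D_0\le1$.

The image of $\mathcal Q$ in $\overline A_\infty$ divides $\cD_1\cD_\epsilon$, so
$\mathcal Q$ is prime to $\varpi$ and therefore divides $\cD_K$. Its leading form
divides $D$. If $\mathcal Q$ were not a unit, then $\cE$ would divide the leading
form of its image in $\overline A_\infty$, and hence would divide
$\det(X_1)\det(X_\epsilon)$. This is false, so $\mathcal Q$ is a unit and
\[
\cD_1\cD_\epsilon\sim\cL_1\cL_\epsilon\quad\text{in }\overline A_\infty .
\]
Apply $\mathrm{ev}_f$. The right side has valuation less than $n_0$, so the sum
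of the two inequalities \eqref{eq:lower} is an equality. Each of them is
therefore an equality, and we have proved our main result.

\begin{theorem}\label{thm:main}
Let $F$ be a totally real field and $k>3$ an integer. Let $f$ be a Hilbert
newform over $F$ of level $1$, trivial character and parallel weight $2k-2$. Let
$p>2k-2$ be a prime unramified in $F$ such that the image of $\rb_f$ contains
$\SL_2(\F_p)$. Then $H^1_f(F,W_f(1-k))$ has finite length, and
\[
\len_{\OO}H^1_f(F,W_f(1-k))=\ord_\varpi L_{\alg}(k,f).
\]
In particular, this Selmer group is non-zero if and only if
$\varpi\mid L_{\alg}(k,f)$.
\end{theorem}

\section{Numerical example}\label{sec:example}

We end by returning to the example of \cite{Br}. Let $F=\Q$, and suppose that
$\rb_f$ is irreducible and $p>8k-11$. The projective image of inertia at $p$
contains an element of order $(p\pm1)/\gcd(p\pm1,2k-3)$. This order is even and
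greater than $4$, so the projective image is not $A_4$, $S_4$ or $A_5$. It is not
dihedral either, because in level $1$ the associated quadratic field would be
ramified at $p$, which would force that order to be $2$. By Dickson's theorem the
image contains $\SL_2(\F_p)$.

Brown considers the newforms $f$ of weight $54$, so that $k=28$, and the prime
$p=516223$. He finds a prime $\varpi$ above $p$ that divides $L_{\alg}(28,f)$,
and he shows that $\rb_f$ is irreducible. To conclude that the Selmer group is
non-zero he also computes four auxiliary $L$-values and rules out congruences
between the conjugates of $f$. Theorem \ref{thm:main} needs neither computation,
and it shows that $H^1_f(\Q,W_f(-27))$ has length exactly
$\ord_\varpi L_{\alg}(28,f)$.

\end{document}
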